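# Online Steiner networks and insertion tours via the analyst's traveling salesman theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the optimal competitive ratio for online Steiner tree in the Euclidean plane is $(2+o(1))\ln n/\ln\ln n$. This closes the gap left by Alon and Azar in 1992 and determines the leading constant. The same formula holds for Steiner forest, in every dimension $d\ge2$, and with or without randomization. We also prove that every insertion heuristic for the Euclidean traveling salesman problem has ratio $O(\log n/\log\log n)$, matching lower bounds from 1994.

## 1. Introduction

Throughout, $(X,|\cdot|)$ is a real Banach space of dimension at least 2, $B(x,r)$ is a closed ball, and $n$ is large. We write
$$\lambda=\ln\ln n,\qquad \tau=\frac{\ln n}{\ln\ln n}.$$
A *network* is a finite union of segments, possibly degenerate. Its cost is its length $\mathcal H^1$.

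In *online Steiner tree*, points of $X$ arrive one at a time. After each arrival the algorithm must enlarge its network so that it connects all the points seen. Nothing may be deleted. In *online Steiner forest*, pairs of points arrive and each pair must be connected. The *competitive ratio* is the supremum, over inputs with at most $n$ requests, of the expected cost divided by the offline optimum. Tree is the special case of forest in which all pairs share a point.

An *insertion tour* is built by taking $n$ points in some order. Each new point $p$ replaces an edge $ab$ of the current tour by $ap$ and $pb$, where $ab$ is chosen to minimize the added length.

### Previous results

The ratio $O(\log n)$ is achievable in every metric space, by Imase and Waxman [IW] for trees and by Berman and Coulston [BC] for forests. It is optimal for general metrics [IW]. In the Euclidean plane, Alon and Azar [AA] proved a lower bound of $\Omega(\tau)$, also for randomized algorithms. Angelopoulos [An] obtained $O(\tau)$ when the optimal tree belongs to a restricted class. To my knowledge, no $o(\log n)$ bound was known for general inputs in the plane.

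Rosenkrantz, Stearns and Lewis [RSL] proved that every insertion tour is within a factor $O(\log n)$ of optimal. Bafna, Kalyanasundaram and Pruhs [BKP] and Azar [Az] gave planar examples with ratio $\Omega(\tau)$. To my knowledge, this gap was also open.

### New results

Condition $(T_q)$, defined in §2, is the necessary half of the analyst's traveling salesman theorem. It holds with $q=2$ in Hilbert spaces and in finite-dimensional spaces, with $q=\max(2,p)$ in $\ell_p$ for $1<p<\infty$, and with some $q$ in every superreflexive space. Implicit constants depend only on $X$. For Euclidean spaces they are absolute.

**Theorem A.** There is a deterministic algorithm for online Steiner tree and forest, requiring no knowledge of $n$, whose ratio is $O(\log n)$ in every $X$. If $X$ satisfies $(T_q)$, its ratio is at most $(q+O(\ln\lambda/\lambda))\,\tau$.

**Theorem B.** Every randomized algorithm for online Steiner tree has ratio at least

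1. $(2-O(\ln\lambda/\lambda))\,\tau$ in every $X$;
2. $(p-O(\ln\lambda/\lambda))\,\tau$ in $\ell_p$, for $2<p<\infty$;
3. $\Omega(\log n)$ if $X$ is not superreflexive.

Together these give the optimal ratio for both problems, deterministic or randomized.

| Space | Optimal competitive ratio |
|---|---|
| $\mathbb R^d$ with any norm ($d\ge 2$), or Hilbert space | $(2+o(1))\ln n/\ln\ln n$ |
| $\ell_p$, $1<p<\infty$ | $(\max(2,p)+o(1))\ln n/\ln\ln n$ |
| superreflexive | $\Theta(\log n/\log\log n)$ |
| not superreflexive | $\Theta(\log n)$ |

**Theorem C.** If $X$ satisfies $(T_q)$, every insertion tour of $n$ points has length $O(\tau)$ times the optimum.

So the worst-case ratio of insertion tours in Euclidean space is $\Theta(\log n/\log\log n)$. The upper bound covers, in particular, farthest insertion and random insertion.

### Method

We adapt the strategy by which Badger and Schul [BS] studied rectifiable measures. They control an object that is not a curve by comparing it with a curve. Locations and scales where the curve's beta number is large are paid for by the traveling salesman theorem, and the rest are charged directly. Dividing each local cost by the local mass turns the total into the integral of a pointwise function, their density-normalized Jones function.

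Here the comparison curve is the unknown optimum. We show that, where it is flat, each of its points is charged at most once in every $\Omega(\log\log n)$ consecutive dyadic scales.

## 2. Geometric tools

For $z\in\Gamma\subset X$ put
$$\beta_\Gamma(z,r)=\frac1r\,\inf_{\text{lines }\ell}\ \sup_{y\in\Gamma\cap B(z,r)}\operatorname{dist}(y,\ell).$$
A set is *$r$-separated* if its distinct points are at distance at least $r$.

**Condition $(T_q)$**, for $q\ge2$. For every $\kappa\ge1$ there is $C_\kappa$ such that, for every connected network $\Gamma$ and all $2^k/\kappa$-separated sets $Z_k\subset\Gamma$ ($k\in\mathbb Z$),
$$\sum_k\sum_{z\in Z_k}\beta_\Gamma(z,\kappa2^k)^q\,2^k\le C_\kappa\mathcal H^1(\Gamma).$$

We use the following known theorem. *For every $\kappa>1$, this inequality holds when $\Gamma$ is a rectifiable curve and the $Z_k$ are nested maximal $2^k$-separated subsets of $\Gamma$, provided that $X$ is uniformly convex of power type $q$, or that $X$ is Hilbert or finite-dimensional and $q=2$. In Hilbert spaces the constant depends only on $\kappa$.* This is [BM, Theorem 1.3], which builds on work of Jones [J], Okikiolu [O] and Schul [S].

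The theorem implies $(T_q)$. Choose $h$ with $2^h\ge2\kappa$, and move each $z\in Z_k$ by less than $2^{k-h}$ to a point of the nested net at scale $2^{k-h}$. This map is injective on $Z_k$. Now apply the theorem with $(\kappa+1)2^h$ in place of $\kappa$.

Condition $(T_q)$ is unchanged by passing to an equivalent norm. Every superreflexive space has an equivalent norm that is uniformly convex of some power type [P]. This justifies the list in §1.

### Good centres

Fix a network $\Sigma$ of length $L>0$, not necessarily connected. Let $\Sigma(z)$ be the component containing $z$.

Call two components *adjacent* if their distance is at most the smaller of their lengths. Take a spanning forest of this adjacency graph, and for each of its edges add a shortest segment between the two components. Call the resulting network $\Gamma$, and its components $\Gamma(z)$. Rooting the forest and charging each segment to the child component gives $\mathcal H^1(\Gamma)\le2L$.

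A family $(Z_k)$ of subsets of $\Sigma$ is *admissible* if $Z_k$ is $2^k/4$-separated and $\operatorname{diam}\Sigma(z)>2^{k-1}$ for all $z\in Z_k$. We call $z\in Z_k$ a *centre of scale* $\rho_z=2^k$. Centres of different scales are regarded as distinct.

The open balls of radius $2^k/8$ about the points of $Z_k$ are disjoint, and each contains length at least $2^k/8$ of $\Sigma$. So $2^k\,\#Z_k\le8L$. Also $\rho_z<2L$. Treating the scales below $L/N$ separately gives
$$\sum\rho_z=O(L\log 2N)\quad\text{over any $N$ centres.}\tag{1}$$

Fix $0<\delta\le1/100$. A centre $z$ of scale $\rho$ is *flat* if there is a unit vector $u=u_z$ such that $\Gamma(z)\cap B(z,4\rho)$ lies in the *tube*
$$\{x:\operatorname{dist}(x,z+\mathbb Ru)\le\delta\rho\}.$$
Choose a norm-one functional $\phi$ with $\phi(u)=1$, and put $\pi(x)=\pi_z(x)=\phi(x-z)$. The tube is convex and $\pi$ is 1-Lipschitz. For $x,x'$ in the tube,
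$$|x-z-\pi(x)u|\le2\delta\rho,\qquad |x-x'|\le|\pi(x)-\pi(x')|+4\delta\rho.\tag{2}$$
A flat centre is *good* if $\pi(\Sigma(z)\cap B(z,2\rho))\supset[-\tfrac32\rho,\tfrac32\rho]$.

**Lemma 1.** If $X$ satisfies $(T_q)$, then $\sum_{z\text{ not good}}\rho_z=O(\delta^{-q}L)$.

*Proof.* If $\beta_{\Gamma(z)}(z,4\rho_z)<\delta/8$, translating an approximating line to pass through $z$ shows that $z$ is flat. Applying $(T_q)$ to each component of $\Gamma$ therefore handles the centres that are not flat.

For the others, fix a component $\Sigma_0$ of $\Sigma$. Traversing each of its edges twice gives a 1-Lipschitz surjection $\gamma:[0,T]\to\Sigma_0$ with $T=2\mathcal H^1(\Sigma_0)$. We use a form of truncated variation:
$$V(\rho)=\max_{P=\{0=t_0<\dots<t_N=T\}}\Big(\sum_j|\gamma(t_j)-\gamma(t_{j-1})|-\rho\,\#P\Big).$$
The maximum exists by compactness, since only sets with $\#P\le2+T/\rho$ matter. Let $P_\rho$ attain it. We have $-2\rho\le V(\rho)\le T$ and $V(\rho/2)\ge V(\rho)+\rho\,\#P_\rho/2$. Telescoping gives
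$$\sum_{\rho=2^k\le T}\rho\,\#P_\rho\le6T.\tag{3}$$

Let $z=\gamma(t)$ be flat but not good. Its scale $\rho$ is at most $T$. Let $I_z=[a,b]$ be the maximal interval containing $t$ that $\gamma$ maps into $B(z,2\rho)$. We claim that $I_z$ meets $P_\rho$.

Suppose not. Then $0<a<t<b<T$, and $\gamma(a),\gamma(b)$ are at distance exactly $2\rho$ from $z$. Their $\pi$-values have modulus in $[(2-4\delta)\rho,2\rho]$. The signs agree, since otherwise $z$ would be good. By (2), $|\gamma(a)-\gamma(b)|\le8\delta\rho<\rho$. Adding $a,t,b$ to $P_\rho$ therefore lengthens the inscribed polygon by at least
$$|\gamma(a)-z|+|z-\gamma(b)|-|\gamma(a)-\gamma(b)|>3\rho.$$
This contradicts maximality.

Suppose several intervals $I_{z'}$ of scale $\rho$ share a point, and let $z$ be one of their centres. All these centres lie in $\Sigma_0\cap B(z,4\rho)$. By (2), their $\pi_z$-values are $\rho/5$-separated in $[-4\rho,4\rho]$, so there are at most 41 of them. Thus $\Sigma_0$ has at most $41\,\#P_\rho$ centres of scale $\rho$ that are flat but not good. Apply (3) and sum over components. ∎

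### Density normalization

**Lemma 2.** Suppose finitely many costs $c_i>0$ are given, with scales $\rho_i\in(L/n,2L]$ and Borel sets $E_i\subset\Sigma$ such that $c_i\le\alpha\mathcal H^1(E_i)$. Suppose that whenever $E_i$ meets $E_j$ and $i\ne j$, the scales $\rho_i,\rho_j$ differ by a factor of at least $\Lambda>1$. Then
$$\sum_i c_i\le\alpha L\Big(1+\frac{\ln 2n}{\ln\Lambda}\Big).$$

*Proof.* Put $\widetilde J=\sum_i c_i\chi_{E_i}/\mathcal H^1(E_i)$, so that $\sum c_i=\int_\Sigma\widetilde J\,d\mathcal H^1$. At each point at most $1+\ln(2n)/\ln\Lambda$ terms are nonzero, and each is at most $\alpha$. ∎

## 3. Proof of Theorem A

The algorithm has two online stages. The first proposes edges. The second buys only those parts of a proposed edge that are not close to what has already been built.

### Stage 1: proposing edges

For forests, let $D(v)$ be the distance from the terminal $v$ to its partner. For trees, let $D(v)=\infty$. Call a pair of terminals $v,v'$ *eligible* if $|v-v'|\le\min(D(v),D(v'))$.

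Process the terminals one at a time. For a new terminal $v$, go through the earlier terminals $v'$ eligible with it, in order of increasing distance. Propose the edge $vv'$ unless $v$ and $v'$ are already joined in the abstract graph of proposed edges.

After each terminal is processed, all eligible pairs seen so far are joined. So the proposed graph meets every request. It is acyclic and has fewer than $2n$ edges. For trees this is the greedy rule of [IW], and for forests it is a variant of [BC].

Ignore edges of length zero. List the others in order as segments $S_i=[x_i,y_i]$ of length $r_i$, where $x_i$ is the new terminal. For the analysis, let $\Sigma$ be any network meeting all the requests, and use the notation of §2.

**Lemma 3.** There are an admissible family and distinct centres $z_i$, with scales $\rho_i$, such that $\rho_i/2<r_i\le\rho_i$ and $x_i,y_i\in\Gamma(z_i)\cap B(z_i,\tfrac54\rho_i)$.

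*Proof.* We follow the acyclicity argument of Umboh [U]. Fix $\rho=2^k$ and consider the edges with length in $(\rho/2,\rho]$. Each endpoint of such an edge $S_i$ has $D\ge r_i$, and lies in a component of $\Sigma$ of diameter at least $r_i>\rho/2$.

Let $Z_k$ be a maximal $\rho/4$-separated set of these endpoints. Group the endpoints by assigning each to a centre at distance less than $\rho/4$. Two terminals in one group are at distance less than $\rho/2$, so they are eligible.

Contract the groups. The edges under consideration form a multigraph on $Z_k$ without loops. Suppose it has a cycle, and consider the moment when the last edge of the cycle was proposed. Any two terminals of the cycle lying in one group were already joined: their pair was examined for an earlier terminal, or earlier for the current terminal because it is shorter. So the ends of the last edge were already joined, a contradiction.

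The multigraph is therefore a forest, and its edges can be assigned to distinct incident centres $z_i$. The inclusion in the ball follows. Finally, $\Sigma(x_i)$ and $\Sigma(y_i)$ are equal or adjacent, and one of them is equal or adjacent to $\Sigma(z_i)$. ∎

### Stage 2: building

Give $S_i$ the *tolerance* $w_i=\varepsilon_ir_i$, where $\varepsilon_i=(\ln\ln(i+15))^{-2}\le1$.

We maintain a partition of the past indices into *clusters*. For a cluster $C$, let $N(C)$ be the union of everything bought in the steps belonging to $C$, and let $w(C)=\max_{j\in C}w_j$. When $S_i$ arrives, define the compact sets
$$U_C=\{x\in S_i:\operatorname{dist}(x,N(C))\le\min(w_i,w(C))\}.$$

Walk along $S_i$ from $x_i$ to $y_i$, buying the part walked. On reaching a point $x'$ of some $U_C$, where $C$ has not yet been used in this step, *use* $C$ as follows.

1. Let $x''$ be the last point of $U_C$ on $S_i$.
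2. Buy shortest segments from $x'$ and from $x''$ to $N(C)$. Call them *connectors*.
3. Resume the walk at $x''$.

At the end, merge $i$ and all the used clusters into one cluster.

By induction, $N(C)$ is connected and contains $x_j,y_j$ for all $j\in C$. So the algorithm is feasible. For trees there is only ever one cluster. The rule is then to walk toward the nearest earlier terminal and hop onto the existing tree as soon as it comes within tolerance.

Let $R_i\subset S_i$ be the union of the open segments walked in step $i$.

**Lemma 4.** The total cost is at most $\sum_i\mathcal H^1(R_i)+2\sum_iw_i$. Moreover, $\operatorname{dist}(R_i,R_j)\ge\min(w_i,w_j)$ for $i\ne j$.

*Proof.* The set $R_i$ misses every $U_C$: the walk does not pass a point of $U_C$ before using $C$, and afterwards it is beyond $U_C$. If $j<i$ lies in $C$, then $R_j\subset N(C)$ and $w(C)\ge w_j$. This proves the separation.

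Let $\Phi_i=\sum_Cw(C)$ after step $i$, with $\Phi_0=0$. The connectors of step $i$ cost at most $2\sum_{C\text{ used}}\min(w_i,w(C))$. The sum here is at most the total of the numbers $w_i$ and $w(C)$ ($C$ used) minus the largest of them, which equals $w_i+\Phi_{i-1}-\Phi_i$. Sum over $i$. ∎

### The cost

By (1) and Lemma 3, $\sum r_i=O(L\log n)$. With Lemma 4 this gives the ratio $O(\log n)$ in every $X$.

Now assume $(T_q)$, and take $\delta=(\lambda^2/\ln n)^{1/q}$. Three contributions are $O(L\ln n/\lambda^2)$.

* *Connectors.* Let $N=\lceil e^{\sqrt{\ln n}}\rceil$. By (1), $\sum w_i\le\sum_{i\le N}r_i+\varepsilon_N\sum_i r_i=O(L\ln n/\lambda^2)$.
* *Edges with $\rho_i\le L/n$.* Their total length is at most $2L$.
* *Edges whose centre is not good.* Apply Lemma 1.

For each remaining $i$ with $R_i\neq\emptyset$, write $\pi=\pi_{z_i}$ and define
$$E_i=\{y\in\Sigma(z_i)\cap B(z_i,2\rho_i):\pi(y)\in\pi(R_i)\}.$$
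By Lemma 3 and convexity, $S_i$ lies in the tube of $z_i$. Since $z_i$ is good, $\pi(E_i)=\pi(R_i)$. By (2), $|\pi(x_i)-\pi(y_i)|\ge(1-8\delta)r_i$. As $\pi$ is affine and 1-Lipschitz,
$$\mathcal H^1(E_i)\ge(1-8\delta)\,\mathcal H^1(R_i).$$

Also by (2), each point of $E_i$ is within $4\delta\rho_i$ of $R_i$. So if $E_i$ meets $E_j$ with $i\neq j$, Lemma 4 gives
$$\tfrac12\varepsilon_{2n}\min(\rho_i,\rho_j)\le\operatorname{dist}(R_i,R_j)\le8\delta\max(\rho_i,\rho_j).$$

Apply Lemma 2 with $c_i=\mathcal H^1(R_i)$, $\alpha=(1-8\delta)^{-1}$ and $\Lambda=\varepsilon_{2n}/(16\delta)$. Since $\ln\Lambda=\lambda/q-O(\ln\lambda)$, the remaining cost is at most $(q+O(\ln\lambda/\lambda))\tau L$. Taking the infimum over $\Sigma$ proves Theorem A. ∎

## 4. Proof of Theorem B

We use random inputs, revealed in rounds $0,\dots,k$ and independent of the algorithm's coins. Let $N_j$ be the algorithm's network after round $j$, with $N_{-1}=\emptyset$. Let $\mathcal F_j$ be generated by the algorithm's coins and the input's random choices up to round $j$.

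**Lemma 5.** Let $W_1,\dots,W_k$ be random Borel sets such that always $\mathcal H^1(N_j\cap W_j)\ge\sigma$. Suppose $\mathbb E[\sum_{j\ge i}\chi_{W_j}(x)\mid\mathcal F_i]\le\omega$ for all $x\in X$ and all $i$. Then $\mathbb E\,\mathcal H^1(N_k)\ge k\sigma/\omega$.

*Proof.* We have
$$k\sigma\le\sum_{i=0}^k\int_{N_i\setminus N_{i-1}}\sum_{j\ge i}\chi_{W_j}\,d\mathcal H^1.$$
The set $N_i\setminus N_{i-1}$ is determined by $\mathcal F_i$. Take expectations, conditioning the $i$th term on $\mathcal F_i$. ∎

### Parts 1 and 2

We sharpen the idea of [AA] of repeatedly perturbing a curve at random.

Choose unit vectors $u,v_1,v_2,\dots$ and a norm-one functional $\phi$ with $\phi(u)=1$ and $\phi(v_j)=0$. For part 1, take all $v_j$ equal and put $q=2$. For part 2, take distinct coordinate vectors and put $q=p$. In both cases, for independent random signs and fixed $a_i\in[0,1]$,
$$\mathbb E\Big|\sum_{i\le j}\pm a_iv_i\Big|\le j^{1/q}.\tag{4}$$
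Set
$$K=\lceil\lambda\rceil,\quad \eta=\frac1{K(\ln n)^{1/q}},\quad b=6K^4\lceil(\ln n)^{1/q}\rceil,\quad k=\lfloor\log_b(n-1)\rfloor,\quad s_j=b^{-j}.$$
Then $k=(q-O(\ln\lambda/\lambda))\tau$ and $k\le\ln n$.

Let $a_1,\dots,a_k$ be independent and uniform in $[0,1]$. For $0\le t\le1$ put
$$\gamma_j(t)=tu+\eta\sum_{i=1}^ja_i\operatorname{dist}(t,s_{i-1}\mathbb Z)\,v_i.$$
Round $j$ requests those points $\gamma_j(t)$, $t\in s_j\mathbb Z\cap[0,1]$, that are new. Since $\gamma_i=\gamma_j$ on $s_j\mathbb Z$ for $i\ge j$, there are $b^k+1\le n$ requests, all on $\gamma_k$.

As $b$ is even, the derivatives of the functions $\operatorname{dist}(t,s_{i-1}\mathbb Z)$ are independent signs under Lebesgue measure. So (4) gives
$$\int_0^1|\gamma_j'-u|\,dt\le1/K.\tag{5}$$
In particular, the optimum is at most $1+1/K$.

For $\phi(x)\in[0,1]$ let $h_j(x)=|x-\gamma_j(\phi(x))|$. Define
$$G_j=\{t\in[0,1]:\operatorname{dist}(t,s_{j-1}\mathbb Z)\ge s_{j-1}/K\},\qquad W_j=\{x:\phi(x)\in G_j,\ h_j(x)\le3Ks_j\}.$$

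*Length in $W_j$.* Divide $[0,1]$ into open intervals of length $Ks_j$. Because $2K^2$ divides $b$, the map $\gamma_j$ is affine on each, and $G_j$ is a union of them up to endpoints. Call an interval $I$ *usable* if $I\subset G_j$ and $|\gamma_j'|\le2$ on $I$. By (5), the usable intervals have total length at least $1-3/K$.

Let $I$ be usable. Then $h_j$ is 3-Lipschitz on the slab $\phi^{-1}(I)$. From each of the $K-1$ terminals $\gamma_j(t)$ with $t\in I\cap s_j\mathbb Z$, follow a path in $N_j$ toward the terminal $0$ until it first leaves the slab.

If one of these paths leaves $W_j$ while inside the slab, it has first covered length at least $Ks_j$ in $W_j$. Otherwise, for each such $t$, the set $\phi(N_j\cap W_j)$ contains the whole part of $I$ on one side of $t$. It then covers $I$ except for at most one gap of length $s_j$.

In both cases $N_j\cap W_j$ has length at least $(K-1)s_j$ in the slab. So we may take $\sigma=(1-3/K)(1-1/K)$.

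*Overlap.* Fix $x$ with $\phi(x)\in[0,1]$, and let $A_j$ be the event $h_j(x)\le3Ks_j$. We have $A_j\subset A_{j-1}$, because $h_{j-1}\le h_j+s_{j-1}/2$. If $\phi(x)\in G_j$, then given $\mathcal F_{j-1}$ the values of $a_j$ that produce $A_j$ form a set of diameter at most
$$\frac{6Ks_j}{\eta s_{j-1}/K}\le\frac1K.$$
Hence, if $j$ is the $l$th index after $i$ with $\phi(x)\in G_j$, then $\mathbb P(x\in W_j\mid\mathcal F_i)\le K^{-l}$. So we may take $\omega=K/(K-1)$.

By Lemma 5 the expected cost is at least $(1-O(1/K))k$. Some fixed input forces this expected cost, which proves parts 1 and 2.

### Part 3

The diamond graph $D_k$ is obtained from an edge of length 1 in $k$ steps. Step $j$ replaces each edge by two parallel paths, each made of two edges of length $2^{-j}$.

Johnson and Schechtman [JS] proved that if $X$ is not superreflexive, there is a constant $\Delta$ such that each $D_k$ has a noncontracting $\Delta$-Lipschitz embedding into $X$. Identify vertices with their images. We use the diamond construction of [IW]; Lemma 5 shows that the ambient space does not help the algorithm.

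Round 0 requests the ends of the initial edge. Round $j$ independently chooses one of the two replacements for each edge of the current path, and requests the $2^{j-1}$ new vertices. There are $2^k+1$ requests, and the optimum is at most $\Delta$.

The open balls of radius $2^{-j-1}$ about all vertices created in step $j$ are disjoint, and they miss the two initial vertices. Let $W_j$ be the union of those balls whose centres are requested. We may take $\sigma=1/4$.

A fixed $x$ lies in at most one ball of step $j$. For $j\ge i$, its centre is requested with conditional probability at most $2^{i-j}$ given $\mathcal F_i$. So we may take $\omega=2$. The ratio is at least $k/(8\Delta)$, where $k=\lfloor\log_2(n-1)\rfloor$. ∎

## 5. Proof of Theorem C

The new difficulty is that insertions delete edges. We show that most insertions nevertheless leave the tour permanently close to a piece of the optimum.

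Let the distinct points $p_1,\dots,p_n$ be inserted in this order. Let $T_i$ be the tour after step $i$, viewed as a union of segments, where $T_1$ is a loop of length zero. Let $c_i$ be the cost of insertion $i$, and let $F=\sum c_i$ be the final length.

For $i\ge2$ let $r_i=\min_{j<i}|p_i-p_j|$, and let $\rho_i$ be the power of two with $\rho_i/2<r_i\le\rho_i$. The triangle inequality gives
$$c_i\le2\operatorname{dist}(p_i,T_{i-1})\le2\rho_i.\tag{6}$$

Let $\Sigma$ be the union of the edges of an optimal tour, so that $\Gamma=\Sigma$ and $L$ is at most the optimum. The points of $Z_k=\{p_i:\rho_i=2^k\}$ are more than $2^{k-1}$ apart, and $(Z_k)$ is admissible.

Let $M$ be the least power of two that is at least $(\ln n)^2$, and set
$$A=\lambda^3,\qquad m=\log_2(4M)=O(\lambda),\qquad\delta=(\ln n)^{-1/(2q)},\qquad\theta=5m\delta.$$
For large $n$ we have $20\le A\le M$ and $\theta\le1/100$.

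### Straight insertions

Call $i$ *straight* if the centre $p_i$ is good and, for all $y\in\Sigma$ with $\rho_i/2\le|y-p_i|\le16M\rho_i$, the vector $(y-p_i)/|y-p_i|$ is within $\theta$ of $\pm u_{p_i}$.

**Lemma 6.** $\sum_{i\text{ not straight}}\rho_i=O(m\delta^{-q}L)$.

*Proof.* Say that $z\in\Sigma$ is *flat at level $j$* if $\Sigma\cap B(z,4\cdot2^j)$ is within $\delta2^j$ of a line through $z$.

Suppose $z\in Z_k$ is flat at levels $k,\dots,j$, where $j\le k+m$, with unit directions $u_k=u_z,\dots,u_j$. We claim that
$$\frac{y-z}{|y-z|}\text{ is within $\theta$ of }\pm u_z\quad\text{for all $y\in\Sigma$ with }2^{k-1}\le|y-z|\le4\cdot2^j.\tag{7}$$
Note that if a unit vector is within $\xi$ of $\mathbb Ru_l$, it is within $2\xi$ of $\pm u_l$. Let $h\ge k$ be least with $|y-z|\le4\cdot2^h$. The direction of $y-z$ is within $4\delta$ of $\pm u_h$. For $k\le l<h$, connectedness gives a point of $\Sigma$ at distance $2^{l+1}$ from $z$. Its direction is within $2\delta$ of both $\pm u_l$ and $\pm u_{l+1}$. The total error is at most $4\delta(m+1)\le\theta$, which proves (7).

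By (7) and Lemma 1, it remains to count the flat centres $z\in Z_k$ for which flatness first fails at a level $j\in(k,k+m]$. Let $Y_j$ be a maximal $2^j$-separated subset of $\Sigma$. Such a centre is within $2^j$ of some $y\in Y_j$, and then $\beta_\Sigma(y,5\cdot2^j)\ge\delta/10$. By $(T_q)$, the sum of $2^j$ over these pairs $(j,y)$ is $O(\delta^{-q}L)$.

Fix $k,j,y$, let $Z'$ be the set of corresponding centres, and fix $z_0\in Z'$. Statement (7), with $j-1$ in place of $j$, applies to every pair of distinct points of $Z'$. Hence each $u_z$, $z\in Z'$, is within $2\theta$ of $\pm u_{z_0}$. So the direction between any two points of $Z'$ is within $3\theta$ of $\pm u_{z_0}$.

The $\pi_{z_0}$-values of the points of $Z'$ are therefore $2^k/4$-separated in $[-2^{j+1},2^{j+1}]$. Thus $2^k\,\#Z'=O(2^j)$. Each pair $(j,y)$ occurs for at most $m$ values of $k$. ∎

### Stable insertions

The edges that ever occur form a binary tree: an insertion splits a parent edge into two children. We count an edge among its own descendants. Call one child *shorter* and the other *longer*, breaking ties arbitrarily. We use two consequences of the triangle inequality.

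* A child created by insertion $j$ is at most $c_j$ longer than its parent.
* A set of edges, none a descendant of another, has total length at most $F$.

Orient each child created by insertion $i$ away from $p_i$, and let its descendants inherit that orientation. Call $i$ *stable* if, for one of these two children, every descendant $(a,b)$ satisfies
$$|a-b|\le2M\rho_i\qquad\text{and}\qquad|a-b|-|p_i-b|\le2A\rho_i.\tag{8}$$

**Lemma 7.** The unstable insertions with $\rho_i>L/n$ have total cost $O(F/\lambda)$.

*Proof.* Let $e_i$ be the shorter child created by $i$, and let $d_i$ be its length. Let $H(s)$ be the subtree of edges that have a descendant longer than $s$. Its leaves are themselves longer than $s$, so there are at most $F/s$ of them.

*Case 1: $d_i>M\rho_i$.* The edge split by $i$ is a branching node of $H(M\rho_i)$. So there are at most $F/(M\rho)$ such insertions of scale $\rho$. There are $O(\log n)$ scales, so by (6) the total cost is $O(F\log n/M)=O(F/\log n)$.

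*Case 2: $d_i\le A\rho_i$.* Since $i$ is unstable, both its children lie in $H(2A\rho_i)$. Partition $H(2A\rho)$ into downward paths ending at leaves, continuing to the longer child at each branching node. For each such $i$ of scale $\rho$, the edge $e_i$ starts its own path. Along this path the length goes from at most $A\rho$ to more than $2A\rho$.

To each child that is longer than its parent, attach the real interval between the two lengths. These intervals have total measure at most $2F$. Those along the path from $e_i$ cover $[A\rho_i,2A\rho_i]$. Paths of one scale are disjoint, and the ranges $[A\rho,2A\rho]$ of different scales have disjoint interiors. Hence $\sum A\rho_i\le2F$, and the total cost is at most $4F/A$.

*Case 3: $A\rho_i<d_i\le M\rho_i$.* Say that insertion $j$ *hits* $i$ if it splits a descendant of $e_i$ and creates a child of length at least $\rho_i$.

By the triangle inequality, $|a-b|-|p_i-b|$ increases by at most $c_j$ on passing to either child created by $j$. This quantity is zero for $e_i$. If $h$ is the total cost of the hits on $i$ so far, induction shows that every descendant of $e_i$ created so far satisfies
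$$|a-b|\le d_i+h,\qquad|a-b|-|p_i-b|\le\rho_i+h.\tag{9}$$
Since $i$ is unstable, $h$ eventually exceeds $A\rho_i/10$.

Write $j\to i$ if $j$ hits $i$ and the earlier hits on $i$ cost at most $A\rho_i/10$ in total. Then
$$\sum_{j:\,j\to i}\min(c_j,A\rho_i)\ge A\rho_i/10.\tag{10}$$

Now fix $j$. Suppose $j\to i$ and $j\to i'$, where $i<i'$ both fall under Case 3 and have the same scale $\rho$. Both $e_i$ and $e_{i'}$ are ancestors of the edge split by $j$, so $i'$ split a descendant of $e_i$. By (9) and (6),
$$d_{i'}\le(1.1\,d_i+2\rho)/2\le0.6\,d_i.$$
So each scale has $O(\log M)=O(\lambda)$ indices $i$ with $j\to i$.

Let $x$ be the length of the longer child created by $j$. If $j\to i$ and $A\rho_i\ge c_j$, then
$$\rho_i\le x\le1.1M\rho_i+c_j\le3M\rho_i.$$
This leaves $O(\lambda)$ possible scales. The scales with $A\rho_i<c_j$ contribute a geometric series. Therefore
$$\sum_{i:\,j\to i}\min(c_j,A\rho_i)=O(\lambda^2c_j).$$
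Summing over $j$ and using (10) gives $\sum\rho_i=O(\lambda^2F/A)=O(F/\lambda)$. ∎

### Persistence

Let $i$ be straight and stable. Write $p=p_i$ and $\rho=\rho_i$, and let $(p,b_0)$ be a child witnessing stability. Then $\rho/2<|b_0-p|\le2M\rho$. Replacing $u=u_p$ and $\pi=\pi_p$ by their negatives if necessary, straightness gives $\pi(b_0)>\rho/4$.

**Lemma 8.** For all $t\in[0,\rho/4]$ and all $j\ge i$, we have $\operatorname{dist}(p+tu,T_j)\le28\theta A\rho$.

*Proof.* Starting from $(p,b_0)$, follow an edge $(a,b)$ of the current tour with $\pi(a)\le t<\pi(b)$. When it is split, one child has the same property, and we follow that child.

We show by induction that $|a-p|\le4A\rho$. A newly followed edge shares an endpoint with the previous one. So by (8), both its endpoints lie in $\Sigma\cap B(p,16M\rho)$.

If $|a-p|<\rho$, there is nothing to prove. If $|b-p|<\rho$, then (8) gives $|a-p|\le(2A+2)\rho$. Otherwise, straightness and $\pi(a)\le t<\pi(b)$ show that the directions of $b-p$ and $p-a$ are both within $\theta$ of $u$. Let $\psi$ be a norm-one functional with $\psi(b-p)=|b-p|$. Then
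$$|a-b|\ge\psi(b-a)\ge|b-p|+(1-2\theta)|a-p|,$$
and (8) completes the induction.

Let $x=(1-s)a+sb$ be the point of the edge with $\pi(x)=t$. For $y\in\{a,b\}$, straightness and (2) give
$$|y-p-\pi(y)u|\le2\theta\max(\rho,|y-p|).$$
If $|b-p|\ge\rho$, then $s|b-p|\le2s\pi(b)=2(t-(1-s)\pi(a))\le10A\rho$. So in all cases
$$|x-p-tu|\le2\theta(4A\rho+10A\rho).\qquad∎$$

### Conclusion

Discard the following insertions.

* Those with $\rho_i\le L/n$. They cost at most $2L$.
* Those with $c_i\le\rho_i/\lambda$. They cost $O(\tau L)$, by (1).
* Those that are not straight. They cost $O(\lambda\sqrt{\ln n}\,L)$, by Lemma 6.
* The remaining unstable ones. They cost $O(F/\lambda)$, by Lemma 7.

For each remaining $i$, with the orientation used in Lemma 8, put
$$E_i=\{y\in\Sigma\cap B(p_i,2\rho_i):0\le\pi_{p_i}(y)\le c_i/8\}.$$
Since $p_i$ is good and $c_i/8\le\rho_i/4$, we have $\mathcal H^1(E_i)\ge c_i/8$. By (2) and Lemma 8, every $y\in E_i$ satisfies
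$$|y-p_i|\le c_i/8+2\delta\rho_i\le c_i/4,\qquad\operatorname{dist}(y,T_j)\le30\theta A\rho_i\quad(j\ge i).$$

If $y\in E_i\cap E_j$ with $i<j$, then (6) gives
$$c_j/2\le\operatorname{dist}(p_j,T_{j-1})\le c_j/4+30\theta A\rho_i.$$
Since $c_j>\rho_j/\lambda$, it follows that $\rho_i/\rho_j\ge\Lambda:=(120\theta A\lambda)^{-1}$. Here $\ln\Lambda=\lambda/(2q)-O(\ln\lambda)$.

Lemma 2 with $\alpha=8$ bounds the remaining cost by $O(\tau L)$. Altogether $F\le O(\tau L)+O(F/\lambda)$, so $F=O(\tau L)$. ∎
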